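\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GG}{\mathcal G}
\newcommand{\WW}{\mathcal W}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Attraction by a non-resonant elliptic fixed point]{Wandering domains converging to a non-resonant elliptic fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study fixed points of holomorphic maps of $\C^d$ whose multipliers have modulus one and satisfy no multiplicative relation. For $d=1$, P\'erez-Marco answered a question of Dulac and Fatou by showing that such a point attracts no orbit but its own. We prove that the answer is the opposite for every $d\geq2$: there are automorphisms of $\C^d$, arbitrarily close to any diagonal unitary map, with a fixed point of this kind that attracts an open set. We also show that the Fatou component containing this open set is wandering. The examples are limits of resonant maps, along which the attraction is handed from one resonant monomial to another of higher degree.
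\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the Dulac--Fatou problem in several complex variables. Consider a germ of biholomorphism
$$
F(z)=(\lambda_1z_1,\ldots,\lambda_dz_d)+O(\|z\|^2),\qquad |\lambda_1|=\cdots=|\lambda_d|=1 .
$$
A \emph{resonance} is a relation $\lambda_1^{q_1}\cdots\lambda_d^{q_d}=\lambda_j$ with integers $q_i\geq0$ of sum at least $2$. When there is none, $F$ is formally conjugate to its linear part, which is an isometry. The problem is to decide whether an orbit other than the fixed point can nevertheless converge to $0$. Under Bruno's arithmetic condition the conjugacy converges \cite{Bru72} and there is no such orbit, so the question concerns small divisors.

For $d=1$ the question goes back to Dulac and Fatou, and P\'erez-Marco \cite{PM95,PM18} proved that no such orbit exists, whatever the irrational rotation number. In particular, no wandering domain converges to an irrationally indifferent fixed point. Lyubich, Radu and Tanase \cite{LRT16} carried his theory over to germs with exactly one neutral eigenvalue. At a dissipative semi-Cremer point of $\C^2$, they showed that only the points of the strong stable manifold converge to the origin. Their method is a quasiconformal reduction to one variable, which is not available with two neutral eigenvalues.

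When all the eigenvalues are neutral, the known mechanisms of attraction rely on resonances. This holds for germs tangent to the identity \cite{Hak98,Mor26}, for one-resonant and multi-resonant germs \cite{BZ13,BRZ13}, and for the Fatou components built from them \cite{BRS21}. Chatal and Stolovitch \cite{CS26} recently conjugated one-resonant germs to polynomial normal forms on sectorial domains, under Diophantine and positivity assumptions. Lisboa and Rib\'on \cite{LR21} used Cremer multipliers for the opposite purpose of producing germs all of whose local orbits are finite. There is a related question in symplectic dynamics, where Fayad, Marco and Sauzin \cite{FMS17} found smooth maps with an orbit attracted by an elliptic point with independent frequencies; see \cite{FK18,FPSS26} for the real-analytic side of that subject. Those eigenvalues come in pairs with product $1$, so they are resonant in the above sense. As far as we know, the holomorphic problem was open in every dimension $d\geq2$, even for a single orbit.

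We show that attraction without resonance does occur for all $d\geq2$. It occurs for global automorphisms of $\C^d$, and the attracted set can be a whole wandering Fatou component. Wandering components in $\C^2$ are known for transcendental automorphisms \cite{FS98}, polynomial skew-products \cite{ABDPR,AB22} and H\'enon maps \cite{BB23}. In none of the examples we know of do the orbits converge to a point of $\C^2$.

Our starting point is the device of \cite{CS26}, which has its roots in \cite{BZ13}. There the resonant monomial is promoted to an independent variable, the map is normalized in powers of that variable along its zero set, and orbits are described by a Fatou coordinate together with linearizing functions. We apply this device at parameters where \emph{two} monomials $u=x^ay$ and $w=x^p$ are resonant, and promote both. Initially $u$ drives a ball $K$ towards the axis $\{y=0\}$. A small perturbation destroys the resonances $u$ and $w$ but keeps $uw$, which takes over and brings $K$ to a part of the axis much closer to the origin. In the variables $(u,w)$ the perturbation is one explicit polynomial vector field, independent of $a$ and $p$, so the step can be repeated indefinitely. No resonance survives in the limit.

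Several other ingredients are borrowed. Passing to a limit through rational rotation numbers is in the spirit of Anosov and Katok \cite{AK70}. Destroying the resonance $u$ is an instance of parabolic implosion \cite{Dou94}. Orbits that converge parabolically to a rotating line appear in \cite{JL03,BBP19,Rep19}. The principle of contracting a ball enough at each stage for it to survive the next one is familiar from \cite{CV01,BB23}.

\section{Main results}

\begin{defi}
A fixed point of a holomorphic map is \emph{totally irrational} if the eigenvalues $\lambda_1,\ldots,\lambda_d$ of the differential have modulus $1$ and $\lambda_1^{q_1}\cdots\lambda_d^{q_d}\neq1$ for all $q\in\Z^d\setminus\{0\}$.
\end{defi}

Such a point has no resonance, so the map is formally linearizable there.

\begin{defi}
A \emph{Fatou component} of $F\in\Aut(\C^d)$ is a connected component $\Omega$ of the set of points near which $(F^n)_{n\geq0}$ is a normal family. It is \emph{wandering} if the sets $F^n(\Omega)$ are pairwise disjoint.
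\end{defi}

We give $\Aut(\C^d)$ the topology of locally uniform convergence of the maps and of their inverses. It is induced by a complete metric.

\begin{thm}[Attraction without resonance]\label{main}
Let $d\geq2$ and let $D$ be a diagonal unitary matrix. Every neighborhood of $D$ in $\Aut(\C^d)$ contains an automorphism $F$ such that $0$ is a totally irrational fixed point of $F$, and $F^n\to0$ uniformly on some closed ball $K\subset\C^d\setminus\{0\}$ of positive radius.
\end{thm}

\begin{thm}[Wandering]\label{wander}
The automorphism of Theorem \ref{main} can be chosen so that the Fatou component $\Omega$ containing the interior of $K$ is wandering. The iterates $F^n$ converge to $0$ locally uniformly on $\Omega$.
\end{thm}

\begin{rem}
The range $d\geq2$ is optimal by \cite{PM95}. For $d=2$ our map preserves the line $\{y=0\}$ and acts on it as an irrational rotation. We do not prescribe the eigenvalues, and we do not decide whether a \emph{periodic} Fatou component can converge to a totally irrational fixed point.
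\end{rem}

\subsection{Notations}
We work in $\C^2$ until the last paragraph of the article, with coordinates $(x,y)$ and the maximum norm. We put $E=\{y=0\}$. Vector fields act as derivations, and $\exp X$ is the time-one map of $X$.

The letter $C$ denotes absolute constants. We fix an even integer $b\geq20$, large with respect to these constants, and set
$$
k=\frac b2,\quad \alpha=1-\frac1b,\quad \ell=10b^2,\quad \kappa=\frac1{10\ell},\quad M=40b^2,\quad m=2bM+1 .
$$
We also fix $p_0$ with $e^{\pi b/p_0}<1+\kappa$. For $(u,w)\in(\C^*)^2$ we write
$$
U=u^{-b},\qquad Z=w^{-k}.
$$
These are local coordinates. Along a trajectory or an orbit, $u$ and $w$ are recovered from them by continuity.

\section{Preparation}

Let $\GG$ be the group of germs along $E$ of the form
$$
H(x,y)=\big(\lambda x+O(y^2),\ \mu y+O(y^3)\big),\qquad\lambda\mu\neq0 .
$$
We call $H$ \emph{unipotent} if $\lambda=\mu=1$. We write $H\equiv H'$ if $H-H'=(O(y^m),O(y^{m+1}))$. This relation is compatible with composition, and its classes are called \emph{jets}. A jet is \emph{polynomial} if the coefficients of the powers of $y$ that define it are polynomials in $x$. Polynomial jets form a group.

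The next lemma uses the commutator technique of Anders\'en and Lempert \cite{AL92}.

\begin{lemma}\label{jets}
Every polynomial jet is the jet of an automorphism of $\C^2$ belonging to $\GG$. For a sequence of polynomial jets of bounded degree tending to the identity, these automorphisms can be chosen to tend to the identity.
\end{lemma}

\begin{proof}
Composing with a diagonal map, we may assume the jets unipotent. Say that a map has level $n\geq1$ if it has the form
$$
\big(x+h_1(x)y^n+O(y^{n+1}),\ y+h_2(x)y^{n+1}+O(y^{n+2})\big),
$$
and call $h_1y^n\partial_x+h_2y^{n+1}\partial_y$ its leading field. Leading fields of level $n$ add under composition. The commutator of maps of levels $n$ and $n'$ has level $n+n'$, and its leading field is, up to sign, the bracket of theirs.

The fields $y^n\partial_x$ and $W_{j,n}=x^jy^n(nx\partial_x-jy\partial_y)$, $j\geq0$, are complete. The flow of the latter is $(xe^{ntx^jy^n},ye^{-jtx^jy^n})$. For $n\geq2$,
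$$
[y^{n-1}\partial_x,W_{j+1,1}]=x^jy^n\big((n(j+1)+1)x\partial_x-(j+1)^2y\partial_y\big).
$$
This field is independent of $W_{j,n}$, the relevant determinant being $j-n(j+1)\neq0$. So these three kinds of fields form a basis of the polynomial leading fields of level $n$.

For each element $W$ of this basis there is a continuous family $(H_t)_{t\in\C}$ of automorphisms of level $n$ with leading field $\pm tW$, with $H_0=\mathrm{id}$, and with polynomial jets of bounded degree. It is either the flow of $W$ or the commutator of $\exp(ty^{n-1}\partial_x)$ and $\exp W_{j+1,1}$. Composing such maps, we match the given jet successively at the levels $n=2,\ldots,m-1$. When the degree is bounded, a fixed finite list of families suffices. The parameters $t$ then depend continuously on the jet and vanish for the identity.
\end{proof}

A \emph{frame} consists of integers $1\leq a\leq p$ with $p\geq p_0$, a primitive $p$-th root of unity $\lambda$, and constants $c_1,c_2\neq0$. We attach to it
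$$
\Lambda=\diag(\lambda,\lambda^{-a}),\qquad (u,w)=\Pi(x,y)=(c_1x^ay,\ c_2x^p),\qquad r=|c_2|^{-1/p},
$$
and call $r$ its \emph{radius}. Note that $\Pi\circ\Lambda=\Pi$.

Let $X=Pu\partial_u+Qw\partial_w$, where $P,Q$ are polynomials in $(u,w)$ that are constant modulo $u^2$. It lifts through $\Pi$ to the polynomial field
$$
\widehat X=\frac{Q\circ\Pi}{p}\,x\partial_x+\Big(P\circ\Pi-\frac ap\,Q\circ\Pi\Big)y\partial_y ,
$$
which commutes with $\Lambda$. The Taylor coefficients in $y$ of its flow solve a triangular system of linear differential equations. Hence $\exp\widehat X\in\GG$ has a polynomial jet. For $X$ of bounded degree, this jet has bounded degree and depends continuously on $X$.

\begin{lemma}\label{compare}
Fix a frame. Let $X$ range over a bounded set of fields as above, of bounded degree. Let $G\equiv\Lambda\circ\exp\widehat X$ range over a relatively compact subset of $\Aut(\C^2)$. For $R_0$ large, put
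$$
\WW=\{|Z|\geq\tfrac12,\ |U|\geq\max(R_0,|Z|^4)\}.
$$
If $\Pi(x,y)\in\WW$, then $|x|\leq2r$ and $y=O(|u|^{1/2})$. Moreover, each coordinate of $\Pi(G(x,y))$ is the corresponding coordinate of $(\exp X)(u,w)$ multiplied by $1+O(|U|^{-M})$. The bounds are uniform.
\end{lemma}

\begin{proof}
On $\WW$ we have $|u|^{1/2}\leq|w|\leq2$. As $|x|=r|w|^{1/p}$ and $a\leq p$, this gives $r|u|^{1/2}\leq|x|\leq2r$ and $|x|^a\geq r^a|u|^{1/2}$, whence $y=O(|u|^{1/2})$.

The maps $G$ and $\Lambda\circ\exp\widehat X$ are uniformly bounded on a fixed polydisc $\{|x|\leq3r,\ |y|\leq c\}$. By the Schwarz lemma their difference is uniformly $(O(y^m),O(y^{m+1}))$. The second map multiplies $x$ and $y$ by factors bounded away from $0$. So the relative errors in $x$ and $y$, and therefore in $u$ and $w$, are $O(|y|^m/|x|)=O(|U|^{-M})$.
\end{proof}

A \emph{normal form} is a polynomial field
\begin{equation}\label{nf}
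N=f(u)u\partial_u+g(u)w\partial_w,\qquad f(u)=-\frac{u^b}{b}+O(u^{3k}),\quad g(u)=O(u^{3k}).
\end{equation}
It satisfies
\begin{equation}\label{tails}
NU=1+O(|U|^{-1/2}),\qquad \partial_U(NU)=O(|U|^{-3/2}),\qquad NZ=O(|U|^{-3/2})Z .
\end{equation}
A \emph{Fatou coordinate} $\phi$ of $N$ is a primitive of $1/NU$ with respect to $U$, for $|\arg u|<\pi/(4b)$ and $u$ small. Thus $N\phi=1$ and $\phi=U+O(|U|^{1/2})$.

\begin{defi}\label{trap}
Let $K$ be a closed ball with center $z_0$. An automorphism $F$ \emph{traps} $K$ if there are a frame, a normal form $N$ with a Fatou coordinate $\phi$, and a unipotent automorphism $\Phi\in\GG$, with the following properties.
\begin{enumerate}
\item $G=\Phi\circ F\circ\Phi^{-1}$ belongs to $\GG$, and $G\equiv\Lambda\circ\exp\widehat N$.
\item The functions $(u_n,w_n)=\Pi\circ G^n\circ\Phi$ satisfy, uniformly on $K$,
$$
n^{1/b}u_n\to1,\qquad\phi(u_n)-n\to\theta,\qquad w_n\to\omega .
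$$
\item $\theta(z_0)=0$, $\omega(z_0)=1$, $\max_K|\theta|<1$ and $\max_K|\omega^{-k}-1|<\kappa$.
\end{enumerate}
\end{defi}

The orbit of $z_0$ then approaches the circle of radius $r$ in $E$.

\begin{lemma}\label{start}
Every neighborhood of a diagonal unitary matrix in $\Aut(\C^2)$ contains an automorphism that traps some ball.
\end{lemma}

\begin{proof}
Choose a large prime $p$, and $\lambda$ and $a$, so that $\Lambda$ is close to the given matrix. Take $N=-b^{-1}u^{b+1}\partial_u$, $c_2=1$ and $c_1$ small. Lemma \ref{jets} gives an automorphism $G\equiv\Lambda\circ\exp\widehat N$ close to $\Lambda$. By Lemma \ref{compare}, its orbits satisfy in $\WW$
$$
U_{n+1}=U_n+1+O(|U_n|^{-2}),\qquad w_{n+1}=w_n\big(1+O(|U_n|^{-3})\big).
$$
Choose $z_0$ with $w=1$ and $u>0$ small. By induction, orbits starting near $z_0$ stay in $\WW$ and satisfy $\Re U_n\geq\Re U_0+n/2$. So $U_n-n$ and $w_n$ converge uniformly near $z_0$, the latter to a nonzero limit. Adjust $c_2$, which does not change $\widehat N$, and the constant in $\phi$, so that $\omega(z_0)=1$ and $\theta(z_0)=0$. Then $G$ traps a small ball centered at $z_0$, with $\Phi=\mathrm{id}$.
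\end{proof}

\section{Change of resonant monomial}

This section is devoted to the inductive step.

\begin{prop}\label{step}
Let $F$ trap $K$, with integers $(a,p)$ and radius $r$. There are an integer $n_0$ and automorphisms $F_\delta\to F$, indexed by a sequence $\delta\to0$, with the following properties.
\begin{enumerate}
\item[(i)] $F_\delta$ traps $K$, with integers $(a+p,p')$ and radius $r'$, where $p'\to\infty$ and $r'\to0$.
\item[(ii)] $\|F_\delta^n(z)\|<3r$ for all $z\in K$ and $n\geq n_0$.
\item[(iii)] For some $n=n(\delta)\to\infty$, the second component $\mathsf y$ of $F_\delta^n$ satisfies
\begin{equation}\label{thin}
\max_K\Big|\frac{\mathsf y}{\mathsf y(z_0)}-1\Big|<|\mathsf y(z_0)|^{1/3}.
\end{equation}
\end{enumerate}
\end{prop}

We keep the notation of Definition \ref{trap}, and $\delta$ is always small. The symbols $O$ and $o$ refer to $\delta\to0$. They may depend on $b$ and $F$, and they are uniform in time and in the initial point. The same holds for the positive constants denoted by $c$.

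\subsection{The perturbation}
Write $\lambda=e^{2\pi ij_0/p}$. Let $p'$ range over the large integers such that $p$ divides $j_0p'+1$. Define $\eps$ and $\delta$ by $\eps=2\pi b/p'=\delta^{b^2}$, and put
$$
L=\delta^{-1/2},\qquad\rho=\delta\eps^{-1/b}=\delta^{1-b},\qquad\beta=\delta^{4b},\qquad B=-ie^{-i\pi/b}\rho^2\beta .
$$
Thus $|B|=\delta^{2b+2}$. We shall use the three times
$$
n_1=\lfloor\delta^{-1}\rfloor,\qquad n_2=\lfloor\delta^{-2b}\rfloor,\qquad n_3=\lfloor\eps^{-4}\rfloor .
$$
Let $X_0=\frac{i\eps}b(w\partial_w-u\partial_u)$ and
$$
X=N+X_0-\frac Bb(uw)^b\,u\partial_u-\frac{\delta}{bk}\,u^{b-1}w^k\Big(1-Lw^{k\ell}\Big(w^{-k}-1-\frac\delta u\Big)\Big)w\partial_w .
$$
This is a polynomial field of the kind considered in Section 3. Its degree is bounded and it tends to $N$. With $\tau=\delta/u$ and $I=Z-1-\tau$, it reads
\begin{equation}\label{X}
\begin{aligned}
XU&=NU+i\eps U+BZ^{-2},\\
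XZ&=NZ-\frac{i\eps}2Z+\frac{\tau}{bU}\big(1-LZ^{-\ell}I\big).
\end{aligned}
\end{equation}
The part $X_0$ destroys the resonances $u$ and $w$, and the term in $B$ is the new resonant term. The term $\tau/(bU)$ makes $Z$ large, hence $x$ small. The term in $L$ presses the image of $K$ onto a single complex trajectory, and becomes negligible once $Z$ is large.

The jet of $G^{-1}\circ\Lambda\circ\exp\widehat X$ is polynomial of bounded degree and tends to the identity. By Lemma \ref{jets} there are automorphisms $G_\delta\to G$ with $G_\delta\equiv\Lambda\circ\exp\widehat X$. We set
$$
F_\delta=\Phi^{-1}\circ G_\delta\circ\Phi .
$$
From now on $(u_n,w_n)=\Pi\circ G_\delta^n\circ\Phi$, and $U_n,Z_n$ are the corresponding values of $U,Z$. Lemma \ref{compare} applies to this family.

The number $\lambda'=\lambda e^{i\eps/(bp)}$ equals $e^{2\pi ij_1/p'}$, where $j_1p-j_0p'=1$. It is therefore a primitive $p'$-th root of unity, and
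\begin{equation}\label{Lambda}
\Lambda':=\Lambda\circ\exp\widehat X_0=\diag(\lambda',\lambda'^{-(a+p)}).
\end{equation}

\begin{lemma}\label{entry}
Uniformly on $K$, we have $\phi(u_{n_1})-n_1\to\theta$ and $w_{n_1}\to\omega$. For every large $n_0$ and all sufficiently small $\delta$, we have $(u_n,w_n)\in\WW$ and $|U_n|\geq n/2$ for $n_0\leq n\leq n_1$.
\end{lemma}

\begin{proof}
Fix $n_0$ large. Let $n_0\leq n\leq n_1$. As long as $|\phi(u_n)-n|\leq2$ and $|Z_n-1|\leq2\kappa$, Lemma \ref{compare}, \eqref{tails} and \eqref{X} give
\begin{align*}
\phi(u_{n+1})-\phi(u_n)-1&=O(\eps n+|B|+n^{-2}),\\
Z_{n+1}-Z_n&=O(n^{-3/2}+\eps+\delta Ln^{-\alpha}).
\end{align*}
The sums of the right-hand sides over $n_0\leq n\leq n_1$ are $O(n_0^{-1/2})+o(1)$. Since $G_\delta^{n_0}\to G^{n_0}$, Definition \ref{trap} shows that the two inequalities hold at $n_0$ and persist up to $n_1$. Letting $\delta\to0$ and then $n_0\to\infty$ gives the limits.
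\end{proof}

In particular $(u_{n_1},w_{n_1})$ lies in the set
$$
\mathcal S=\{|\phi-n_1|\leq1,\ |Z-1|\leq\kappa\},
$$
where $u=U^{-1/b}$ and $w=Z^{-1/k}$ are principal values. By a \emph{trajectory} we mean a real-time solution of $X$ that belongs to $\mathcal S$ at time $t=n_1$.

\subsection{Stability of the trajectories}

\begin{lemma}\label{early}
For $n_1\leq t\leq n_2$, every trajectory satisfies $U=t+O(t^{1/2})$, $|I|\leq2\kappa$ and $|\arg Z|\leq3\kappa$.
\end{lemma}

\begin{proof}
Assume that $|\phi-t|\leq2$ and $|I|\leq2\kappa$ up to some time. Then $U=t+O(t^{1/2})$ and $\tau=\delta t^{1/b}(1+O(t^{-1/2}))$. Hence $|Z|\geq1-2\kappa$ and $|\arg Z|\leq3\kappa$.

We have $X\phi=1+O(\eps t+|B|)$ and $\eps n_2^2+|B|n_2\to0$, so $|\phi-t|\leq1+o(1)$. Next, $X\tau=\frac{\tau}{bU}XU$ and $XU=1+O(t^{-1/2})$. Therefore
$$
XI=-\frac{L\tau}{bUZ^\ell}\,I+O\big((1+\delta t^{1/b})(t^{-3/2}+\eps)\big).
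$$
The argument of $\tau/(UZ^\ell)$ is at most $0.3+o(1)$ in absolute value, so the first term does not increase $|I|$. The integral of the second term over $[n_1,n_2]$ is $o(1)$. As $\tau=o(1)$ at time $n_1$, we get $|I|\leq\kappa+o(1)$. Both assumptions are strictly improved, so they hold up to $n_2$.
\end{proof}

At times of order $1/\eps$, the term $i\eps U$ makes $U$ travel around a circle through $0$. We have to show that the term in $B$ pushes $U$ away from this circle, and that $Z$ stays large meanwhile. Put
$$
s=\eps t,\qquad V=i\eps U,\qquad Y=1+V,\qquad\zeta=e^{i\pi/(2b)}Z/\rho ,
$$
with $V^{1/b}=e^{i\pi/(2b)}\tau/\rho$ and $V^{-\alpha}=V^{1/b}/V$. Then \eqref{X} becomes
\begin{equation}\label{scaled}
\frac{dY}{ds}=iY+\beta\zeta^{-2}+e_1,\qquad
\frac{d\zeta}{ds}=-\frac i2\zeta+\frac ibV^{-\alpha}\big(1-LZ^{-\ell}I\big)+e_2,
\end{equation}
where, by \eqref{tails},
$$
e_1=O(\eps^{1/2}|V|^{-1/2}),\qquad e_2=O(\eps^{1/2}|\zeta||V|^{-3/2}).
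$$

The main part of the second equation is solved by the function
$$
\Psi(\eta)=\frac1b\int_0^\infty e^{\sigma/2}(e^{\eta+\sigma}-1)^{-\alpha}\,d\sigma,\qquad\Re\eta\geq0 .
$$
Here $(e^\eta-1)^{-\alpha}$ means $e^{-\alpha\eta}(1-e^{-\eta})^{-\alpha}$, with the principal value of the last factor. The function $\Psi$ is continuous on the closed half-plane, and holomorphic near each of its points outside $2\pi i\Z$. It satisfies
\begin{equation}\label{ode}
\Psi'(\eta)+\tfrac12\Psi(\eta)=-\tfrac1b(e^\eta-1)^{-\alpha}.
\end{equation}

\begin{lemma}\label{psi}
Let $Y=e^\eta$ with $\Re\eta>0$. Put $\Delta=\min(1,|Y-1|)$ and $q=\Delta^{1/b}$. Then
$$
|\Psi(0)-1|\leq\frac3b,\qquad|\Psi(\eta)|\leq\Psi(0)-\Big(1-\frac2b\Big)q,\qquad|\Psi'(\eta)|\leq\frac Cb|Y-1|^{-\alpha}.
$$
\end{lemma}

\begin{proof}
Put $\xi=e^\sigma-1$. Then $\Psi(0)=\frac1b\int_0^\infty(1+\xi)^{-1/2}\xi^{-\alpha}d\xi$, and splitting the integral at $\xi=1$ gives the first inequality. Since $|Y|\geq1$, we have $\Re\big(Y\overline{(Y-1)}\big)\geq0$. Hence
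\begin{equation}\label{pyth}
|Ye^\sigma-1|^2=|Y\xi+Y-1|^2\geq|Y|^2\xi^2+|Y-1|^2 .
\end{equation}
In particular $|Ye^\sigma-1|\geq\max(\xi,\Delta)$, and
\begin{align*}
\Psi(0)-|\Psi(\eta)|&\geq\frac1b\int_0^\Delta(1+\xi)^{-1/2}(\xi^{-\alpha}-\Delta^{-\alpha})\,d\xi\\
&\geq\frac1b\int_0^\Delta\big((1-\xi)\xi^{-\alpha}-\Delta^{-\alpha}\big)d\xi\geq\Big(1-\frac2b\Big)q .
\end{align*}
By \eqref{pyth} we also have $|Ye^\sigma-1|^2\geq|Y-1|^2(1+\xi^2/4)$. This gives $|\Psi(\eta)|\leq Cb^{-1}|Y-1|^{-\alpha}$, and \eqref{ode} gives the last inequality.
\end{proof}

We write $\widetilde Y=e^{-is}Y$ and $\tilde\zeta=e^{is/2}\zeta$, and define $\Delta$ and $q$ from $Y$ as in Lemma \ref{psi}.

\begin{lemma}\label{capture}
Every trajectory is defined up to time $n_3$. For $\eps n_2\leq s\leq1$,
\begin{equation}\label{first}
\tfrac12s^{1/b}\leq|\zeta|\leq2s^{1/b},\qquad|V-(e^{is}-1)|\leq\tfrac12|e^{is}-1| .
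\end{equation}
For $1\leq s\leq\eps n_3$,
\begin{equation}\label{late}
|\widetilde Y-1-\beta s|\leq Cb^{-1/2}\beta s,\qquad|\zeta|\geq\frac q2,\qquad|\tilde\zeta-1|\leq1-q+Cb^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Times $s\leq1$.} Let $s_2=\eps n_2$ and
$$
\chi(s)=\frac ib\int_0^se^{i\sigma/2}(e^{i\sigma}-1)^{-\alpha}d\sigma
=\frac1b\int_0^se^{i(\pi+\sigma)/(2b)}\Big(2\sin\frac\sigma2\Big)^{-\alpha}d\sigma .
$$
The second expression shows that $|s^{-1/b}\chi(s)-1|\leq C/b$ for $0<s\leq1$. By \eqref{ode},
\begin{equation}\label{chi}
\chi(s)+e^{is/2}\Psi(is)=\Psi(0).
\end{equation}
At $s=s_2$, Lemma \ref{early} gives $\widetilde Y=1+O((\eps s_2)^{1/2})$ and $\zeta=V^{1/b}+O(1/\rho)$. Hence $\tilde\zeta=\chi(s_2)+O(\delta^{b-1})$ there. Note that $s_2^{1/b}\sim\delta^{b-2}$.

Assume \eqref{first} up to some time. The first equation of \eqref{scaled} gives
$$
\widetilde Y=1+O\big(\beta s^{1-2/b}+(\eps s)^{1/2}\big).
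$$
As $\beta s^{-2/b}\leq\delta^{2b}$ and $\eps/s\leq1/n_2$, it follows that $V=(e^{is}-1)(1+O(\delta^b))$. We also have $|Z|\geq1/(3\delta)$ and $I=O(|Z|)$, so $LZ^{-\ell}I=O(\delta^b)$. Finally $\int|e_2|\,ds=O(n_2^{-1/2})=O(\delta^b)$. The second equation of \eqref{scaled} now yields
\begin{equation}\label{zetachi}
\tilde\zeta(s)=\chi(s)+O(\delta^{b-1}).
\end{equation}
These estimates strictly improve \eqref{first}, which therefore holds up to $s=1$. Inserting \eqref{zetachi} in the first equation, and using $\eps^{1/2}=o(\beta)$, we get
\begin{equation}\label{Yone}
|\widetilde Y(1)-1-\beta|\leq C\beta/b .
\end{equation}

\textbf{An almost conserved quantity.} For $s\geq1$, let $\eta(s)$ be the continuous logarithm of $Y$ with $\eta(1)=i+O(\beta)$. While $|Y|>1$ we have $V^{-\alpha}=(e^\eta-1)^{-\alpha}$, because the two branches agree at $s=1$. Put
$$
J=e^{is/2}\big(\zeta+\Psi(\eta)\big),\qquad h(s)=\min(1,\beta s/2).
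$$
By \eqref{chi} and \eqref{zetachi}, $J(1)=\Psi(0)+O(\delta^{b-1})$. By \eqref{scaled} and \eqref{ode},
\begin{equation}\label{J}
e^{-is/2}\frac{dJ}{ds}=\Psi'(\eta)\Big(\frac{d\eta}{ds}-i\Big)+e_2-\frac ibV^{-\alpha}LZ^{-\ell}I .
\end{equation}
Since $h^{1/b}\geq\delta^4/2$, the inequalities
\begin{equation}\label{boot}
|\widetilde Y-1-\beta s|\leq\beta s/2,\qquad|J-\Psi(0)|\leq b^{-1/2}h^{1/b}
\end{equation}
hold strictly at $s=1$. Assume that they hold up to some time $s\leq\eps n_3$.

Then $|Y|\geq1+\beta s/2$, so $|V|\geq\beta s/2$ and $\Delta\geq h$. Lemma \ref{psi} gives the last two inequalities of \eqref{late}. In particular $|\zeta|\leq3$ and $|Z|\geq\rho\delta^4/4\geq1/\delta$. Moreover $e_1=O((\eps/\beta)^{1/2})=o(\beta)$, so
\begin{equation}\label{eta}
\Big|\frac{d\eta}{ds}-i\Big|\leq\frac{5\beta}{q^2|Y|}=o(1).
\end{equation}
As $|Y|\geq1$, we have $\Delta\geq\frac1\pi\dist(\Im\eta,2\pi\Z)$. With \eqref{eta}, this gives the following bounds on the part of each interval $[j,j+1]$, $j\geq1$, where \eqref{boot} is assumed:
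\begin{equation}\label{unit}
\int\Delta^{-1/2}ds\leq C,\qquad\int\Delta^{-3/2}ds\leq Ch(j)^{-1/2}.
\end{equation}

\textbf{The drift of $Y$.} We have $1-q\leq b^{-1}\log(1/\Delta)$ and $q^{-2}\leq\Delta^{-1/4}$. Hence
$$
|\tilde\zeta^{-2}-1|\leq Cq^{-2}(1-q+b^{-1/2})\leq Cb^{-1/2}\Delta^{-1/2}.
$$
Now $d\widetilde Y/ds=\beta\tilde\zeta^{-2}+o(\beta)$. So \eqref{Yone} and \eqref{unit} give the first inequality of \eqref{late}.

\textbf{The variation of $J$.} By Lemma \ref{psi} and \eqref{eta}, the first term on the right of \eqref{J} is at most $Cb^{-1}\beta|V|^{-\alpha}q^{-2}|Y|^{-1}$.

For $\beta s\leq2$ this is at most $Cb^{-1}\beta\Delta^{-3/2}$. By \eqref{unit}, its integral over $[1,s]$ is then at most
$$
Cb^{-1}\beta\sum_{1\leq j\leq s}(\beta j)^{-1/2}\leq Cb^{-1}(\beta s)^{1/2}\leq Cb^{-1}h^{1/b}.
$$
For $\beta s\geq2$ we have $q=h=1$. The term is then at most $Cb^{-1}\beta(\beta s)^{-3/2}$, whose integral over this range is at most $C/b$.

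The integral of $|e_2|$ is $O(\eps^{1/2}\beta^{-3/2})=O(\delta^b)$. Since $I=O(n_3)$, the integral of the last term of \eqref{J} is $O(\eps n_3\cdot\beta^{-1}L\delta^\ell n_3)=O(\delta^b)$. Altogether,
$$
|J-\Psi(0)|\leq Cb^{-1}h^{1/b}+O(\delta^{b-1}).
$$
As $b$ is large, both inequalities of \eqref{boot} are strictly improved. They therefore hold up to $s=\eps n_3$.
\end{proof}

We record the consequences that will be needed. Note that $XU=Y+o(1)$, and that $|U|\geq\beta s/(2\eps)$ and $|Z|\leq3\rho$ for $s\geq1$. Along every trajectory, for $n_1\leq t\leq n_3$,
\begin{equation}\label{summary}
\frac{n_1}2\leq|U|\leq2n_3,\qquad|Z|\geq\frac34,\qquad|Z|^4=o(|U|),\qquad|XU|\geq\frac12 .
\end{equation}
Furthermore,
\begin{equation}\label{summary2}
XZ=O(1),\qquad\int_{n_1}^{n_3}|U|^{-3/2}dt=o(1),\qquad|Z|\geq\frac1{3\delta}\ \text{ for }t\geq n_2 .
\end{equation}

\subsection{Contraction onto one complex trajectory}
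We use the coordinates $(U,Z)$. Since $XU\neq0$, a solution of the variational equation along a trajectory can be written $A(t)X+\Gamma(t)\partial_Z$.

\begin{lemma}\label{var}
The fundamental matrix of the variational equation from time $t'$ to time $t$ is $O(n_3^3)$, for $n_1\leq t'\leq t\leq n_3$. If $A(n_1)$ and $\Gamma(n_1)$ are $O(1)$, then for $n_2\leq t\leq n_3$
$$
A(t)=A(n_1)+o(1),\qquad\Gamma(t)=O(e^{-cL}).
$$
\end{lemma}

\begin{proof}
The field $X$ is itself a solution of the variational equation, and its determinant with $AX+\Gamma\partial_Z$ is $\Gamma\cdot XU$. Liouville's formula and the $U$-component of the variational equation give
\begin{equation}\label{AG}
\frac d{dt}(\Gamma\cdot XU)=(\operatorname{div}X)\,\Gamma\cdot XU,\qquad\frac{dA}{dt}=-\frac{2BZ^{-3}}{XU}\,\Gamma .
\end{equation}
By \eqref{tails} and \eqref{X},
$$
\operatorname{div}X=\frac{i\eps}2+O(|U|^{-3/2})-\frac{L\tau}{bUZ^\ell}\Big(1-\frac{\ell I}Z\Big).
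$$
For $t\leq n_2$, Lemma \ref{early} gives $|\ell I/Z|\leq1/4$ and $|\arg(\tau U^{-1}Z^{-\ell})|\leq0.3+o(1)$. So the last term has negative real part. For $t\leq\delta^{-b}$ we also have $|Z|\leq3$, and this real part is at most $-cL\delta t^{-\alpha}$. Its integral over $[n_1,\delta^{-b}]$ is thus at most $-cL$. By \eqref{summary2}, the integral of the modulus of the last term over $[n_2,n_3]$ is $O(L\delta^\ell n_3^2)=o(1)$.

Consequently $|\Gamma\cdot XU|$ never grows by more than a bounded factor. Between $n_1$ and any $t\geq\delta^{-b}$ it is multiplied by $O(e^{-cL})$.

A unit vector at time $t'$ has $A,\Gamma=O(1)$, and $XU=O(n_3)$. Hence $\Gamma(t)=O(n_3)$ and $A(t)=O(n_3^2)$, which proves the first assertion. At time $n_1$ we have $XU=O(1)$. So in the second assertion $\Gamma=O(1)$ throughout, and $\Gamma=O(e^{-cL})$ for $t\geq\delta^{-b}$. By \eqref{AG}, $A$ varies by $O(|B|\delta^{-b}+n_3e^{-cL})=o(1)$.
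\end{proof}

\begin{lemma}\label{shadow}
For $z\in K$, let $(U(t),Z(t))$ be the trajectory starting at $(u_{n_1}(z),w_{n_1}(z))$. Then, for $n_1\leq n\leq n_3$,
$$
\|(U_n,Z_n)-(U(n),Z(n))\|\leq\eps^{20}.
$$
In particular $(u_n,w_n)\in\WW$ for these $n$.
\end{lemma}

\begin{proof}
By \eqref{X} and \eqref{summary}, the polydisc of radius $1/10$ around any point of the trajectory lies in $\WW$, and the first and second derivatives of $X$ are $O(1)$ on it. Let $E_n$ be the difference to be estimated. While it is small, Lemma \ref{compare} gives
$$
E_{n+1}=D_nE_n+O(\|E_n\|^2)+O(\delta^{M-1}),
$$
where $D_n$ is the fundamental matrix from $n$ to $n+1$. We have $E_{n_1}=0$. If $\|E_j\|\leq\eps^{20}=\delta^{M/2}$ for all $j\leq n$, then Lemma \ref{var} gives $\|E_{n+1}\|=O(n_3^4\delta^{M-1})=O(\eps^{24}/\delta)$. This is less than $\eps^{20}$.
\end{proof}

Let $z\in K$. Join the points of $\mathcal S$ corresponding to $z_0$ and $z$ by a segment in the coordinates $(\phi,Z)$, parametrized by $[0,1]$. By Lemma \ref{entry}, its tangent vector has $A=\theta(z)+o(1)$ and $\Gamma=O(1)$. Let $\gamma_t$ be the image of this segment at time $t$ under the flow. By Lemma \ref{var}, for $n_2\leq t\leq n_3$ the tangent vector of $\gamma_t$ is
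\begin{equation}\label{tangent}
(\theta(z)+o(1))\,X+O(e^{-cL})\,\partial_Z .
\end{equation}
Note that $e^{-cL}$ is smaller than every power of $\delta$.

\subsection{The new normal form}
Rescale $u$ and $w$ to
$$
\tilde u=e^{-i\pi/(2b)}\eps^{-1/b}u,\qquad\tilde w=e^{-i\pi/(2bk)}\rho^{1/k}w,
$$
so that $V=\tilde u^{-b}$ and $\zeta=\tilde w^{-k}$. We say that a field $P\tilde u\partial_{\tilde u}+Q\tilde w\partial_{\tilde w}$ has \emph{order} $j$ if $\tilde u^j$ divides $P$ and $Q$.

\begin{lemma}\label{newnf}
There is a change of coordinates $(\hat u,\hat w)=H(\tilde u,\tilde w)$, which is a finite composition of time-one maps of polynomial fields of order $b-2$, with the following properties. It is defined on $\{|\tilde u|<c,\ |\tilde w|<4\}$, where $\hat u/\tilde u$ and $\hat w/\tilde w$ are $1+O(\tilde u^{b-2})$. In the new coordinates, with $v=\hat u\hat w$,
$$
X=X_0+N'+R,\qquad N'=\eps\big(f_1(v)\hat u\partial_{\hat u}+g_1(v)\hat w\partial_{\hat w}\big).
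$$
Here $f_1=-\frac\beta bv^b+O(v^{3k})$ and $g_1=O(v^{3k})$ are polynomials, and $R\hat u/\hat u$ and $R\hat w/\hat w$ are $O(\eps\hat u^m)$. All bounds are uniform in $\delta$.
\end{lemma}

\begin{proof}
By \eqref{nf} and \eqref{scaled}, $\eps^{-1}X$ is a polynomial field in $(\tilde u,\tilde w)$ with bounded degree and bounded coefficients. Up to terms of order $3k$, it equals
\begin{multline*}
\frac ib(\tilde w\partial_{\tilde w}-\tilde u\partial_{\tilde u})-\frac1b\big(i\tilde u^b+\beta\tilde u^b\tilde w^b\big)\tilde u\partial_{\tilde u}\\
+\big(\tilde u^{b-1}Q_1(\tilde w^k)+\tilde u^{b-2}Q_2(\tilde w^k)\big)\tilde w\partial_{\tilde w}
\end{multline*}
for some polynomials $Q_1,Q_2$. The bracket with the linear part multiplies a term with coefficient $\tilde u^j\tilde w^{j'}$ by $i(j'-j)/b$. So the resonant terms are those with $j=j'$, and the other divisors are at least $1/b$ in modulus. Since $k$ divides neither $b-1$ nor $b-2$, the only nonlinear resonant term displayed is the one in $\beta$.

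For $j=b-2,\ldots,m-1$ in turn, we remove the non-resonant terms of degree $j$ in $\tilde u$ by the usual Poincar\'e--Dulac step. That is, we conjugate by the time-one map of the polynomial field of order $j$ that solves the homological equation. The coefficient of each power of $\tilde u$ remains a polynomial in $\tilde w$ with bounded degree and coefficients, so the bounds are uniform. Orders add under brackets. The new terms created at step $j$ therefore have order $j+b-2\geq2b-4\geq3k$, which gives the form of $f_1$ and $g_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
\textbf{The new Fatou coordinate.} Put $T=(\eps\beta v^b)^{-1}$. Since $\eps\leq\beta^3$,
$$
N'T=1+O(\beta^{-1}|v|^k)=1+O(\eps^{-1}|T|^{-1/2}).
$$
By \eqref{late}, at time $n_3$ every trajectory has $q=1$, $\tilde u=o(1)$ and $|\tilde\zeta-1|\leq Cb^{-1/2}$. Moreover
$$
\eps\beta T=(1+o(1))V\zeta^2=(1+o(1))(\widetilde Y-e^{-is})\tilde\zeta^2 .
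$$
As $b$ is large, it follows that $|T/n_3-1|\leq1/10$.

Let $u'$ be the constant multiple of $v$ such that $u'^{-b}=T$ and $|\arg u'|<\pi/(4b)$ at these points. One constant serves for all trajectories, because $\mathcal S$ is connected. On $\{|\arg T|<\pi/4,\ |T|>n_3/4\}$, let $\psi$ be the primitive of $1/N'T$ that equals $n_3$ at $T=n_3$. Then
$$
N'\psi=1,\qquad X_0\psi=0,\qquad\psi=T(1+O(\eps)).
$$

Along $\gamma_{n_3}$ we have $X\psi=1+o(1)$ and $X\log\hat w=\frac{i\eps}b(1+o(1))$. Near this curve, the gradients of $\psi$ and $\log\hat w$ with respect to $(U,Z)$ are $O(n_3)$. Let $\psi_n(z)$ and $\hat w_n(z)$ be the values of $\psi$ and $\hat w$ at $(u_n(z),w_n(z))$. Integrating \eqref{tangent} and using Lemma \ref{shadow}, we obtain
\begin{equation}\label{spread}
\psi_{n_3}(z)-\psi_{n_3}(z_0)=\theta(z)+o(1),\qquad
\log\frac{\hat w_{n_3}(z)}{\hat w_{n_3}(z_0)}=\frac{i\eps}b\big(\theta(z)+o(1)\big).
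\end{equation}

\textbf{Times $n\geq n_3$.} Suppose that $|\psi_n-n|\leq n/5$ and $1/2\leq|\hat w_n|\leq2$. Then $|Z_n|$ is comparable to $\rho$, $|U_n|$ to $\beta n$, and $|\hat u|^{-b}$ to $\eps\beta n\geq n^{1/2}$. So the point lies in $\WW$. Both $R$ and the error in Lemma \ref{compare} produce relative errors $O(n^{-3})$. Therefore
$$
\psi_{n+1}=\psi_n+1+O(n^{-2}),\qquad
\log\frac{\hat w_{n+1}}{\hat w_n}=\frac{i\eps}b+O\big(\eps(\eps\beta n)^{-3/2}+n^{-3}\big).
$$
The sums of these errors over $n\geq n_3$ are $O(\eps^4)$ and $O((\eps/\beta)^{3/2})=o(\eps)$. By induction, our supposition holds for all $n\geq n_3$. The sequences $\psi_n-n$ and $e^{-in\eps/b}\hat w_n$ converge uniformly on $K$, and their limits also satisfy \eqref{spread}.

\textbf{Proof of (i).} Lifting the fields that define $H$ through $\Pi$, we obtain a unipotent $\widehat H\in\GG$ that commutes with $\Lambda$ and has a polynomial jet. By Lemma \ref{jets}, choose an automorphism $\Phi_1\equiv\widehat H$, and put $\Phi'=\Phi_1\circ\Phi$. The field $R$ has order $m$, and $X_0$ commutes with $N'$. So \eqref{Lambda} gives
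$$
G':=\Phi'\circ F_\delta\circ\Phi'^{-1}\equiv\Lambda'\circ\exp\widehat{N'} .
$$

We take the frame with integers $(a+p,p')$, root of unity $\lambda'$, and monomials $u'=c_1'x^{a+p}y$ and $w'=c_2'x^{p'}$. The constant $c_1'$ is determined by the above definition of $u'$, and $c_2'$ is chosen below. In this frame, $\widehat{N'}$ is the lift of
$$
\eps(f_1+g_1)\,u'\partial_{u'}+\frac{p'}p\,\eps g_1\,w'\partial_{w'} .
$$
Since $u'^b=\eps\beta v^b$, this is a normal form \eqref{nf}, and $\psi$ is a Fatou coordinate for it.

Fix $\delta$ and write $G'^n\circ\Phi'=(x_n,y_n)$. Replacing $\widehat H$ by $\Phi_1$ multiplies these coordinates by $1+O(n^{-3})$ as $n\to\infty$, with a constant depending on $\delta$. This does not affect the limits found above. Hence $n^{1/b}u'_n\to1$ and $\psi(u'_n)-n\to\theta'$ uniformly on $K$. After adding a constant to $\psi$, we have $\theta'(z_0)=0$, and $\theta'=\theta+o(1)$ by \eqref{spread}. So $\max_K|\theta'|<1$ for small $\delta$.

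The ratio $x_{n+1}/(\lambda'x_n)$ tends to $1$, and its $p$-th power differs from $1$ by a uniformly summable amount. So $\lambda'^{-n}x_n$ converges uniformly on $K$ to a continuous function $\xi$ without zeros. By \eqref{spread} and the connectedness of $K$,
$$
\Big|\log\frac{\xi(z)}{\xi(z_0)}\Big|\leq\frac{\eps}{bp}=\frac{2\pi}{pp'}\qquad(z\in K).
$$
Take $c_2'=\xi(z_0)^{-p'}$. Then $w'_n\to\omega'=(\xi/\xi(z_0))^{p'}$, and
$$
|\omega'^{-k}-1|\leq e^{\pi b/p}-1<\kappa .
$$
Thus $F_\delta$ traps $K$. Its radius is $r'=|\xi(z_0)|=O(\rho^{-1/(kp)})$, which tends to $0$.

\textbf{Proof of (ii).} For $n_0$ large and $\delta$ small, we have shown that $(u_n,w_n)\in\WW$ and $|U_n|\geq n_0/2$ for all $n\geq n_0$. By Lemma \ref{compare}, the points of $G_\delta^n(\Phi(K))$ then satisfy $|x|\leq2r$ and $y=O(n_0^{-1/(2b)})$. Since $\Phi$ fixes $E$ pointwise, (ii) holds for a fixed large $n_0$.

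\textbf{Proof of (iii).} Take $n=n_2$. By Lemma \ref{early}, \eqref{summary2}, \eqref{tangent} and Lemma \ref{shadow}, the ratios $u_n/u_n(z_0)$ and $w_n/w_n(z_0)$ are $1+O(\delta)$ on $K$. By connectedness, the same holds for the two components $x,y$ of $G_\delta^n\circ\Phi$.

At this time $|u_n|\sim\delta^2$, so $c\delta^2\leq|y|=O(\delta)$ by Lemma \ref{compare}. Also $\mathsf y=y(1+O(y^2))$. The left side of \eqref{thin} is therefore $O(\delta)$, and the right side is at least $c\delta^{2/3}$.
\end{proof}

\section{Passage to the limit}

\subsection{Proof of Theorem \ref{main} for $d=2$}
Let $\mathcal A$ be the set of automorphisms in $\GG$ with $|\lambda|=|\mu|=1$. It is closed in $\Aut(\C^2)$, hence complete. It contains every automorphism that traps a ball. Lemma \ref{start} gives $F_0$ trapping a ball $K$, and a closed ball $\mathcal B_0$ of $\mathcal A$, centered at $F_0$, inside the given neighborhood of $D$. The ball $K$ does not meet $E$, because $E$ is invariant and $u_n\neq0$ on $K$ for large $n$.

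We construct automorphisms $F_j$ trapping $K$, with integers $(a_j,p_j)$ and radii $r_j$. We also construct nested closed balls $\mathcal B_j\subset\mathcal A$ centered at $F_j$. As soon as $F_j$ is chosen, we fix an integer $\nu_j$ at least as large as the $n_0$ that Proposition \ref{step} provides for $F_j$, with $\nu_j>\nu_{j-1}$ if $j\geq1$.

Given $F_j$ and $\mathcal B_j$, the proposition yields $F_{j+1}$ in the interior of $\mathcal B_j$ such that
$$
r_{j+1}<\frac1{j+1},\qquad a_{j+1}=a_j+p_j>j+1,\qquad p_{j+1}>(j+1)(a_{j+1}+1),
$$
and such that \eqref{thin} holds at some time $\nu_j'\geq j$. The map $F=F_{j+1}$, with eigenvalues $\lambda$ and $\mu$ at $0$, has the following properties:
\begin{enumerate}
\item $\max_K\|F^n\|<3r_j$ for $\nu_j\leq n\leq\nu_{j+1}$;
\item $\lambda^{q_1}\mu^{q_2}\neq1$ for $0<\max(|q_1|,|q_2|)\leq j+1$;
\item the second component of $F^{\nu'_j}$ satisfies \eqref{thin}.
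\end{enumerate}
Property (2) holds because $\lambda$ has order $p_{j+1}$, $\mu=\lambda^{-a_{j+1}}$, and $0<|q_1-a_{j+1}q_2|<p_{j+1}$.

These are finitely many open conditions on $F\in\mathcal A$. We choose $\mathcal B_{j+1}\subset\mathcal B_j$, of radius at most $2^{-j}$, on which they all hold.

Let $F$ be the common point of the balls $\mathcal B_j$. It satisfies (1), (2) and (3) for every $j$. By (1), $F^n\to0$ uniformly on $K$. By (2), the origin is totally irrational.\qed

\subsection{Proof of Theorem \ref{wander} for $d=2$}
Let $F$ be the map just constructed. Every limit of its iterates on $\Omega$ vanishes on the interior of $K$, hence identically. So $F^n\to0$ locally uniformly on $\Omega$. Since $F$ rotates $E$, the open set $\Omega$ does not meet $E$. Thus the second component $\mathsf y_n$ of $F^n$ has no zero in $\Omega$.

Suppose that $\Omega$ is not wandering. As $F$ is invertible, $F^\nu(\Omega)=\Omega$ for some $\nu\geq1$. Choose balls $K_0,\ldots,K_l$ of equal radius with the following properties:
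\begin{itemize}
\item $K_0\subset K$ is centered at $z_0$, and $K_l$ is centered at $F^\nu(z_0)$;
\item the center of $K_{i+1}$ lies in $K_i$;
\item the concentric balls $4K_i$ are relatively compact in $\Omega$.
\end{itemize}
Let $n=\nu'_j$ with $j\to\infty$, and put $\Theta=-\log|\mathsf y_n(z_0)|$, which tends to $+\infty$. Continue the function $\varphi=\log(\mathsf y_n/\mathsf y_n(z_0))$, with $\varphi(z_0)=0$, along this chain of balls. For large $j$ we have $|\mathsf y_n|<1$ on every $4K_i$, so $\Re\varphi\leq\Theta$ there.

By \eqref{thin}, $\varphi=O(e^{-\Theta/3})$ on $K_0$. Assume that $\varphi=O(e^{-c\Theta})$ on $K_i$ for some $c>0$, and restrict $\varphi$ to the complex lines through the center of $K_i$. The Borel--Carath\'eodory inequality gives $\varphi=O(\Theta)$ on $3K_i$. Hadamard's three circles theorem then gives $\varphi=O(e^{-c'\Theta})$ on $2K_i\supset K_{i+1}$, for some $c'>0$. After $l$ steps we obtain
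$$
\frac{\mathsf y_{n+\nu}(z_0)}{\mathsf y_n(z_0)}=e^{\varphi(F^\nu(z_0))}\longrightarrow1 .
$$
On the other hand, $F\in\GG$ and $F^n(z_0)\to0$, so this ratio tends to $\mu^\nu\neq1$. This contradiction shows that $\Omega$ is wandering.\qed

\subsection{Higher dimensions}
Let $d\geq3$. Apply the above to the first two entries of $D$, and put $\mathcal J=\det DF/(\lambda\mu)$. This entire function has no zero, and $\mathcal J(0)=1$. Choose $\lambda_3,\ldots,\lambda_d$ of modulus $1$, close to the remaining entries of $D$, so that $\lambda,\mu,\lambda_3,\ldots,\lambda_d$ satisfy no multiplicative relation. Define
$$
\widetilde F(z,z_3,\ldots,z_d)=\big(F(z),\ \lambda_3\mathcal J(z)z_3,\ldots,\lambda_d\mathcal J(z)z_d\big),\qquad z\in\C^2 .
$$
This is an automorphism of $\C^d$, which can be taken as close to $D$ as we wish. The origin is a totally irrational fixed point of $\widetilde F$.

The $n$-th iterate multiplies each $|z_i|$, $i\geq3$, by $|\det DF^n(z)|$. By Cauchy's estimates this factor tends to $0$ locally uniformly on $\Omega$. Hence $\widetilde F^n\to0$ locally uniformly on $\Omega\times\C^{d-2}$, and therefore on the Fatou component $\widetilde\Omega$ that contains this set.

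The projection of $\widetilde\Omega$ to $\C^2$ is a connected open set containing $\Omega$ on which $F^n\to0$ locally uniformly. It must therefore equal $\Omega$. So $\widetilde\Omega=\Omega\times\C^{d-2}$, which is wandering. Taking any closed ball in $\widetilde\Omega$ completes the proofs of Theorems \ref{main} and \ref{wander}.\qed

\end{document}
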